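\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Good elliptic operators and John domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a bounded domain in $\R^n$, $n\ge3$, carries a uniformly elliptic operator whose Green function is comparable to the distance to the boundary if and only if it is a John domain with Ahlfors regular boundary of dimension $n-1$. The coefficient can be chosen smooth and scalar, and the elliptic measure is then comparable to the Hausdorff measure. No rectifiability, self-similarity or Harnack chain condition is assumed. We also characterise the domains for which some Green function is comparable to a given positive power of the distance. In the opposite direction, for all $n\ge2$ and $n-1\le d<n$ we construct an Ahlfors regular set of dimension $d$ on which every elliptic measure is singular. This answers a question of Perstneva.
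\end{abstract}

\tableofcontents

\section{Introduction}

Two geometric features govern the absolute continuity of harmonic measure. The first is rectifiability, which is necessary by \cite{AHM3TV}. The second is connectivity, and an example of Bishop and Jones \cite{BJ} shows that it cannot be dispensed with. For corkscrew domains with Ahlfors regular boundary of codimension one, the two were combined in \cite{AHMMT}: harmonic measure is weak-$A_\infty$ exactly when the boundary is uniformly rectifiable and the domain satisfies a weak local John condition. Rectifiability remains necessary for operators close to the Laplacian \cite{HMMTZ}. On regular boundaries of dimension larger than $n-1$, harmonic measure is always singular \cite{Az2}.

The picture changes when one is free to choose the operator. David and Mayboroda \cite{DM} found an operator
\begin{equation}\label{op}
L=-\dv a\nabla,\qquad C^{-1}\le a\le C,
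\end{equation}
with a continuous scalar coefficient, whose elliptic measure on the four corner Cantor set is comparable to $\Hd^1$. Perstneva \cite{P} did the same, with $\Hd^d$, for a family of Koch-type snowflakes. Both papers work in the plane and use self-similarity to draw the level lines of a Green function comparable to a power of the distance to the boundary. (For special Cantor sets of small dimension the Laplacian itself will do, see \cite{DJJ,CJT}.)

The most general question raised in \cite{P} is whether every Ahlfors regular unrectifiable set admits an operator \eqref{op} with absolutely continuous elliptic measure. For sets of dimension $d<n-2$, where the natural operators are degenerate, the answer is yes \cite{DEM}. The same paper \cite{P} asks for a construction in higher dimensions, where conjugate functions are not available. Here we show that the answer to the first question is no. We also determine, in all dimensions $n\ge3$, exactly which domains have a Green function of the kind found in \cite{DM,P}.

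Let us fix the terminology. Let $\Omega\subset\R^n$ be a bounded domain and put $\delta(X)=\dist(X,\partial\Omega)$. An \emph{elliptic operator} is an operator $L=-\dv A\nabla$ with $A$ real, measurable, bounded and uniformly elliptic, not necessarily symmetric. It is \emph{smooth and scalar} if it has the form \eqref{op} with $a\in C^\infty(\Omega)$. The Green function $G_L(X,\cdot)$ solves the transposed equation away from $X$, and is related to the elliptic measure by
\begin{equation}\label{riesz}
\int_{\partial\Omega}\psi\,d\omega_L^X=-\int_\Omega A^T\nabla G_L(X,\cdot)\cdot\nabla\psi
\end{equation}
for smooth $\psi$ vanishing near $X$. We refer to \cite{GW,HKM} for the standard theory. A compact set $E$ is \emph{$d$-regular} if $\Hd^d(E\cap B(x,r))\approx r^d$ for $x\in E$ and $0<r\le\diam E$. The domain is a \emph{John domain} if there are $X_0\in\Omega$ and $c>0$ such that every $X\in\Omega$ is joined to $X_0$ by a curve $\gamma$ with $\delta(Z)\ge c\,\mathrm{length}(\gamma[X,Z])$ for all $Z\in\gamma$.

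Our main result is the following.

\begin{thm}\label{main}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain and let $X_0\in\Omega$. The following are equivalent.
\begin{enumerate}
\item $\Omega$ is a John domain and $\partial\Omega$ is $(n-1)$-regular.
\item There is an elliptic operator $L$ such that $G_L(X_0,\cdot)\approx\delta$ near $\partial\Omega$.
\item There is a smooth scalar operator with the same property.
\end{enumerate}
For any such operator, $\omega_L^{X_0}\approx\Hd^{n-1}|_{\partial\Omega}$, and $\omega^X_L\le C\delta(X)^{1-n}\Hd^{n-1}|_{\partial\Omega}$ for all $X\in\Omega$.
\end{thm}

A John domain can approach the same piece of boundary from several sides that communicate only through very small holes. The operator must keep all these sides in balance over infinitely many scales. That this can always be done is special to codimension one: the corresponding statement is false for boundaries of larger dimension (Section~\ref{s:open}). For a general dimension $d$ the right condition is the existence of a \emph{conservative $d$-flow}, defined in Section~\ref{s:flows}. Informally, one should be able to send mass to the boundary along John curves so that each Whitney cube of side $\ell$ is crossed by a mass comparable to $\ell^d$.

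\begin{thm}\label{general}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain, let $X_0\in\Omega$ and let $d>n-2$. The following are equivalent.
\begin{enumerate}
\item $\Omega$ carries a conservative $d$-flow.
\item There is an elliptic operator $L$ such that $G_L(X_0,\cdot)\approx\delta^{d+2-n}$ near $\partial\Omega$.
\item There is a smooth scalar operator with the same property.
\end{enumerate}
In this case $\Omega$ is a John domain and $\partial\Omega$ is $d$-regular. For any such operator, $\omega_L^{X_0}\approx\Hd^d|_{\partial\Omega}$, and $\omega^X_L\le C\delta(X)^{-d}\Hd^d|_{\partial\Omega}$ for all $X\in\Omega$.
\end{thm}

Without connectivity, even qualitative absolute continuity can be out of reach for all operators at once. This holds in the plane as well.

\begin{thm}\label{negative}
Let $n\ge2$ and $n-1\le d<n$. There is a totally disconnected $d$-regular set $E\subset B(0,1)$, purely unrectifiable if $d=n-1$, with the following property. For every elliptic operator $L$ on $\Omega=B(0,2)\setminus E$, the measure $\omega_L^X|_E$ is singular with respect to $\Hd^d|_E$ and is carried by a set of Hausdorff dimension at most $n-1$.
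\end{thm}

The last theorem shows that, as far as dimension is concerned, these examples are the worst possible.

\begin{thm}\label{almost}
Let $n\ge3$ and $n-2<s<d\le n-1$. Let $\Omega\subset\R^n$ be a bounded domain such that
\begin{equation}\label{content}
\Hd^d_\infty(B(x,r)\setminus\Omega)\ge cr^d\qquad\text{for }x\in\partial\Omega,\ 0<r<\diam\Omega .
\end{equation}
Then there is a smooth scalar operator $L$ such that $\omega^X_L(B(x,r))\le C(r/\delta(X))^s$ for all $X\in\Omega$, $x\in\partial\Omega$ and $r>0$.
\end{thm}

Thus on any regular set of dimension $d>n-2$ in $\R^n$, $n\ge3$, the dimension of the elliptic measure can be pushed above every number smaller than $\min(d,n-1)$. For simply connected planar domains and matrix coefficients, a bound of this kind with $s=1$ follows from Bishop's theorem on Lipschitz quasiconformal maps \cite{Bi}.

\begin{rem}
The construction of the coefficient needs $n\ge3$ at one point, to let wires pass each other without meeting. We do not know whether Theorems \ref{main}, \ref{general} and \ref{almost} hold in the plane.
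\end{rem}

Section~\ref{s:flows} introduces flows. In Section~\ref{s:coef} we turn a flow into a coefficient, by building an electrical network inside $\Omega$ and tuning it with Brouwer's theorem. The approximation of high-contrast media by networks, and the use of fibres to create nonlocal links in three dimensions, are ideas from homogenisation \cite{BK,CS}. In Section~\ref{s:green} we recover a flow from a Green function. Section~\ref{s:sides} is the geometric part of Theorem~\ref{main}. It shows that, near a large piece of the boundary, a John domain has essentially at most two sides. Dilworth's theorem then produces a flow, and the positive results are proved in Section~\ref{s:proof}. Theorem~\ref{negative} is proved in Section~\ref{s:cantor}, and Section~\ref{s:open} contains variants and questions.

\section{Flows on Whitney cubes}\label{s:flows}

Until the end of Section~\ref{s:proof}, $\Omega\subset\R^n$ is a bounded domain, $n\ge3$, and
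$$E=\partial\Omega,\qquad d>n-2,\qquad \alpha=d+2-n>0.$$
Let $\W$ be the family of maximal closed dyadic cubes $V\subset\Omega$ with $\dist(V,E)\ge4\diam V$. We write $\ell(V)$ for the side of $V$, and $x_V$ for a point of $E$ nearest to $V$. Then
$$4\sqrt n\,\ell(V)\le\delta(X)\le10\sqrt n\,\ell(V)\quad\text{and}\quad|X-x_V|\le11\sqrt n\,\ell(V)\qquad\text{for }X\in V.$$
The cubes of side $2^{-j}$ form the \emph{generation} $\W_j$. After a dilation we may assume that the largest cubes form $\W_0$. Two cubes are \emph{neighbours} if they meet; their generations then differ by at most one. Let $\rho$ be the distance in the graph of neighbours. We shall often use that a path of length $\lesssim r$ on which $\delta\gtrsim r$ meets a bounded number of cubes.

A \emph{step} is a pair $e=(V,V')\in\W_j\times\W_{j+1}$. Its \emph{length} is $\rho(V,V')$, and we put $\ell(e)=\ell(V)$. An \emph{$R$-descent} is a sequence of cubes in which consecutive terms form steps of length at most $R$. Moving from $V$ straight towards $x_V$, we see that every cube is the start of a step of length at most $C_n$. The possibility of moving in the other direction is the John condition.

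\begin{lm}\label{parent}
$\Omega$ is a John domain if and only if there is $R_0$ such that every $V\in\W_j$, $j\ge1$, can be given a parent $pV\in\W_{j-1}$ with $\rho(V,pV)\le R_0$.
\end{lm}

\begin{proof}
Suppose that $\Omega$ is a John domain. We may take its centre in a cube of $\W_0$. Follow the John curve from a point $X\in V$ until it first meets a cube of $\W_{j-1}$. On this arc $\delta\lesssim\ell(V)$, so its length is $\lesssim\ell(V)$. Also $\delta(Z)\ge\max(c|Z-X|,\delta(X)-|Z-X|)\gtrsim\ell(V)$. Hence the arc meets a bounded number of cubes. Conversely, the chains of neighbours joining $V,pV,p^2V,\dots$ give a John curve from $V$ to $\W_0$, and $\W_0$ is finite.
\end{proof}

\begin{defn}
Let $\phi\ge0$ be a function on steps which vanishes on steps longer than some $R$. Put
$$\phi^+(V)=\sum_{V'}\phi(V,V'),\qquad \mu(V)=\phi^+(V)-\sum_U\phi(U,V).$$
We call $\phi$ a \emph{$d$-flow} if $\phi^+(V)\approx\ell(V)^d$ and $\mu(V)\ge0$ for all $V\in\W$. It is \emph{conservative} if the source $\mu$ vanishes outside $\W_0$.
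\end{defn}

For a finite set $S\subset\W$, let $\partial^+S$ be the set of steps in the support of $\phi$ that leave $S$, let $\partial^-S$ be the set of those that enter $S$, and let $\partial S$ be their union. Then
\begin{equation}\label{balance}
\phi(\partial^+S)-\phi(\partial^-S)=\mu(S)\ge0 .
\end{equation}
If $S\ne\emptyset$ then $\phi(\partial^+S)>0$, as one sees by looking at a smallest cube of $S$.

\begin{lm}\label{saturate}
If $\Omega$ carries a $d$-flow, then it carries one whose support $\Ed$ has these properties:
\begin{enumerate}
\item[a)] $\phi(e)\approx\ell(e)^d$ for all $e\in\Ed$;
\item[b)] any two neighbours are linked by at most two steps of $\Ed$, if orientation is ignored.
\end{enumerate}
If the first flow is conservative, so is the second.
\end{lm}

\begin{proof}
We may assume that $R\ge C_n+1$. Call a step \emph{heavy} if $\phi(e)\ge c\,\ell(e)^d$. If $c$ is small, every cube has an outgoing heavy step, and every cube $V'$ with $\mu(V')<\phi^+(V')/2$ has an incoming one. For each step $e=(V,V')$ of length at most $R$ we make one modification, chosen in terms of the original flow.

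If $\mu(V')\ge\phi^+(V')/2$, we add $\kappa\ell(e)^d$ to $\phi(e)$. Otherwise we choose heavy steps $(V,U')$ and $(U,V')$, subtract $\kappa\ell(e)^d$ from both, and add the same amount to $(V,V')$ and $(U,U')$. This second operation does not change $\mu$, and it is the only one that occurs for a conservative flow.

Each step and each cube is involved a bounded number of times. So for small $\kappa$ the heavy steps lose at most half of their flow, $\mu$ stays nonnegative, and a) holds. The new support contains all steps of length at most $C_n+1$, which gives b).
\end{proof}

\section{Building the coefficient $a$ from a flow}\label{s:coef}

\begin{prop}\label{realise}
Suppose that $\Omega$ carries a $d$-flow. Then there are a smooth scalar operator $L$ and a function $u\approx\delta^\alpha$ on $\Omega$ such that $Lu=g$, where $g\ge0$ is locally bounded. If the flow is conservative, $g$ has compact support in $\Omega$.
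\end{prop}

The proof occupies this section. Take a flow as in Lemma~\ref{saturate}. We use a small number $\tau$, which depends only on $n$ and $\alpha$, and a much smaller number $\eps$, which is chosen last. Until Step 5, no constant depends on $\eps$.

\medskip
{\bfseries Step 1. The network.} Call $(1-\tau)V$ the \emph{core} of $V$, and the rest of the interior of $V$ its \emph{shell}. For each $e=(V,V')\in\Ed$ choose a chain of distinct cubes from $V$ to $V'$, of bounded length, in which consecutive cubes have an $(n-1)$-dimensional intersection. Each cube belongs to a bounded number of chains.

Along each chain we draw a polygonal arc from the core of $V$ to the core of $V'$, running through the shells and meeting the cores perpendicularly. The arcs can be made pairwise disjoint. Indeed, we first give them distinct endpoints, and distinct crossing points on the common faces, taken from a fixed finite pattern. We then join these points inside each shell. Since $n\ge3$, a shell stays connected when finitely many polygonal arcs are removed. Up to translation and dilation only finitely many situations occur in a cube, and we use the same drawing in identical situations.

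Thicken the arcs into disjoint polyhedral tubes. We arrange that the last piece of the tube of $e$ is a small cube $Q_e\subset V'$, which sits on the core of $V'$ and has side $b_e\approx\ell(e)$, $b_e\le\tau\ell(V')$. We call $Q_e$ a \emph{switch}. The \emph{conductor} $K_V$ consists of the core of $V$ and of the tubes that leave it, without their switches. The conductors are disjoint, each is the closure of a connected Lipschitz domain, and two opposite faces of $Q_e$ lie in $K_V$ and $K_{V'}$. Put $K=\bigcup K_V$. There are finitely many local configurations up to similarity, so the Poincar\'e, trace and extension inequalities on the $K_V$ hold with uniform constants.

Fix Lipschitz functions $\zeta_V$ with $\sum\zeta_V=1$ and $|\nabla\zeta_V|\lesssim\ell(V)^{-1}$, each supported within a bounded $\rho$-distance of $V$, such that
\begin{equation}\label{zeta}
\zeta_V=1\text{ on }K_V,\qquad\zeta_V=0\text{ on }K\setminus K_V,\qquad\zeta_V\text{ is affine on every switch.}
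\end{equation}
To get them, extend the values \eqref{zeta} to Lipschitz functions $\tilde\zeta_V$ and put $\zeta_V=\tilde\zeta_V+\theta_V(1-\sum_U\tilde\zeta_U)$, where $\{\theta_V\}$ is a smooth Whitney partition of unity.

Given numbers $t_e\in[\eps,1]$, define
$$a=\eps^{-1}\text{ on }K,\qquad a=t_e\text{ on }Q_e,\qquad a=\eps\text{ elsewhere.}$$
Finally, fix $\lambda>0$ so that
\begin{equation}\label{lambda}
b_e^{n-2}\big(\ell(V)^\alpha-\ell(V')^\alpha\big)\ge2\lambda\phi(e)\qquad\text{for all }e=(V,V')\in\Ed .
\end{equation}

\medskip
{\bfseries Step 2. A truncated problem.} Write $f_V$ for the mean of a function $f$ over $K_V$. Fix $J\ge1$. Let $H_J$ be the space of functions in $H^1(\R^n)$ that vanish on the conductors of generation $\ge J$ and outside the cubes of generation $\le J+N$. Here $N$ is a constant, so large that $\zeta_V\in H_J$ when $V$ has generation $<J$. Let $u\in2^{-J\alpha}+H_J$ solve
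\begin{equation}\label{trunc}
\int a\nabla u\cdot\nabla\psi=\lambda\sum_V\mu(V)\psi_V\qquad\text{for all }\psi\in H_J .
\end{equation}
By the maximum principle $u\ge2^{-J\alpha}$. Put
$$h(V)=\max(\ell(V),2^{-J})^\alpha,\qquad w(V)=u_V/h(V),\qquad w^*=\max_Vw(V).$$
In the generations $\ge J$ we have $w=1$, so $w^*\ge1$. Our aim is to choose the $t_e$ so that $w=1$ everywhere. The constants below depend neither on $J$ nor on the $t_e$.

\begin{lm}\label{energy}
Put $m(V)=h(V)^2\ell(V)^{n-2}$. If $\tau$ and $\eps$ are small enough, then for all $V$
$$\int_{V\setminus K}a|\nabla u|^2\le C(w^*)^2m(V),\qquad\int_{K_V}|\nabla u|^2\le C\eps^2(w^*)^2m(V).$$
\end{lm}

\begin{proof}
Divide the two integrals by $m(V)$, and let $M_1$ and $M_2$ be their maxima over $V$. They are finite, since $\nabla u$ vanishes outside finitely many cubes.

For $V$ of generation $<J$, extend $(u-u_V)|_{K_V}$ to a function $z^V\in H_J$ which is supported near $K_V$, vanishes on the other conductors, and satisfies $\int|\nabla z^V|^2\le C\int_{K_V}|\nabla u|^2$. For the other cubes put $z^V=0$. Test \eqref{trunc} with $z^V$. The right-hand side vanishes and $a\le1$ outside $K$, so
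$$\eps^{-1}\int_{K_V}|\nabla u|^2\le C\big(M_1m(V)\big)^{1/2}\Big(\int_{K_V}|\nabla u|^2\Big)^{1/2}.$$
Hence $M_2\le C\eps^2M_1$.

Put $z=\sum_V(u_V\zeta_V+z^V)$ and $v=u-z$. Then $v\in H_J$, $v=0$ on $K$, and $\int_V|\nabla z|^2\le C((w^*)^2+M_2)m(V)$. Let $\eta$ be equal to $1$ on $V$ and supported in the neighbours of $V$, with $|\nabla\eta|\le C_n/\ell(V)$. Testing \eqref{trunc} with $\eta^2v$ gives
$$\int_{V\setminus K}a|\nabla u|^2\le2\int\eta^2|\nabla z|^2+8\int_{\Omega\setminus K}av^2|\nabla\eta|^2 .$$
For every $U\in\W$ we have
$$\int_{U\setminus K}av^2\le C_n\tau^2\ell(U)^2\int_{U\setminus K}a|\nabla v|^2 .$$
Indeed, outside $K$ the weight is $\eps+\sum(t_e-\eps)\mathbf 1_{Q_e}$. The inequality holds for the constant weight because $v$ vanishes on the core of $U$. It holds on each switch in $U$ because $v$ vanishes on one of its faces. Since $\nabla v=\nabla u-\nabla z$, we obtain
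$$M_1\le C\big((w^*)^2+M_2\big)+C_{n,\alpha}\tau^2M_1 .$$
We fix $\tau$ so that $C_{n,\alpha}\tau^2\le1/2$. For small $\eps$ the term $CM_2\le C\eps^2M_1$ is absorbed as well.
\end{proof}

{\bfseries Step 3. Kirchhoff's law.} For $e=(V,V')\in\Ed$ put $I(e)=t_eb_e^{n-2}(u_V-u_{V'})$. We claim that for every set $S$ of cubes of generation $<J$,
\begin{equation}\label{kirchhoff}
\big|I(\partial^+S)-I(\partial^-S)-\lambda\mu(S)\big|\le C\sqrt\eps\,w^*\phi(\partial S).
\end{equation}
It is essential that the error involves only $\partial S$, and not the whole of $S$.

To prove this, test \eqref{trunc} with $\zeta_S=\sum_{V\in S}\zeta_V$. The right-hand side is $\lambda\mu(S)$. The gradient of $\zeta_S$ vanishes on $K$ and on the switches $Q_e$ with $e\notin\partial S$. If $e\in\partial^\pm S$, the integral over $Q_e$ equals $\pm t_eb_e^{n-2}$ times the difference of the means of $u$ over the two end faces. By the trace inequality and Lemma~\ref{energy}, this is $\pm I(e)+O(\eps w^*\ell(e)^d)$.

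It remains to estimate the integral outside the conductors and switches, where $a=\eps$. By Cauchy--Schwarz and Lemma~\ref{energy}, a cube $U$ contributes at most $C\sqrt\eps\,w^*h(U)\ell(U)^{n-2}$. It contributes nothing unless $\zeta_S$ is nonconstant on $U$. In that case $U$ is within a bounded distance of a cube of $S$ and of a cube outside $S$. By Lemma~\ref{saturate}b) it is then within a bounded distance of some $e\in\partial S$, and $h(U)\ell(U)^{n-2}\approx\phi(e)$. Summing gives \eqref{kirchhoff}.

\medskip
{\bfseries Step 4. Tuning the switches.} Put $t_e=\eps$ for the steps that start in a generation $\ge J$. The numbers $w(V)$ depend continuously on the finitely many remaining $t_e$. Consider the map which replaces each of these $t_e$, $e=(V,V')$, by the point of $[\eps,1]$ nearest to $t_e+w(V)-w(V')$. By Brouwer's theorem it has a fixed point, and there
\begin{equation}\label{bang}
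t_e=1\ \text{ if }w(V)>w(V'),\qquad t_e=\eps\ \text{ if }w(V)<w(V').
\end{equation}
We show that $w=1$ at this point, provided $\eps$ is small.

Suppose that $w^*>1$, and take $S=\{w=w^*\}$. By \eqref{bang} and \eqref{lambda}, $I(e)\ge2\lambda w^*\phi(e)$ on $\partial^+S$, while $|I(e)|\le C\eps w^*\phi(e)$ on $\partial^-S$. By \eqref{balance}, both $\mu(S)$ and $\phi(\partial^-S)$ are at most $\phi(\partial^+S)$. Therefore
$$I(\partial^+S)-I(\partial^-S)-\lambda\mu(S)\ge(\lambda-C\eps)w^*\phi(\partial^+S)\ge\tfrac12(\lambda-C\eps)w^*\phi(\partial S),$$
which contradicts \eqref{kirchhoff}. So $w^*=1$.

Suppose next that $S=\{w<1\}$ is not empty. Now $I(e)\ge2\lambda\phi(e)$ on $\partial^-S$ and $|I(e)|\le C\eps\phi(e)$ on $\partial^+S$. By \eqref{balance},
$$I(\partial^+S)-I(\partial^-S)-\lambda\mu(S)\le-(\lambda-C\eps)\phi(\partial S),$$
which again contradicts \eqref{kirchhoff}. Thus $u_V=h(V)$ for all $V$.

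\medskip
{\bfseries Step 5. Passing to the limit.} Fix $\eps$ and let $J\to\infty$. Along a subsequence every $t_e$ converges, and by Lemma~\ref{energy} the functions $u$ converge weakly in $H^1_{\rm loc}(\Omega)$. In the limit $\eps\le a\le\eps^{-1}$, $u\ge0$, $u_V=\ell(V)^\alpha$, and
$$-\dv a\nabla u=g:=\lambda\sum_V\mu(V)\frac{\mathbf 1_{K_V}}{|K_V|},\qquad0\le g\le C\delta^{\alpha-2}.$$
The weak Harnack inequality for supersolutions gives $u\gtrsim\delta^\alpha$. Harnack's inequality with a right-hand side gives $u\lesssim\delta^\alpha$.

\medskip
{\bfseries Step 6. Mollifying the coefficient.} Enumerate the Whitney partition of unity as $\theta_1,\theta_2,\dots$. Starting from $a_0=a$ and $u_0=u$, put $a_k=a_{k-1}+\theta_k(a^{(k)}-a)$, where $a^{(k)}$ is a mollification of $a$. Then $\eps\le a_k\le\eps^{-1}$. Put $u_k=u_{k-1}+y_k$, where $y_k\in H^1_0(\Omega)$ solves
$$-\dv a_k\nabla y_k=\dv\big((a_k-a_{k-1})\nabla u_{k-1}\big),$$
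so that $-\dv a_k\nabla u_k=g$. As the radius of mollification tends to zero, $y_k\to0$ in $H^1$, and also locally uniformly by De Giorgi's theorem. We choose the radius so that $|y_k|\le2^{-k-1}u_{k-1}$ near the support of $\theta_k$. Outside this support $y_k$ is a solution and $u_{k-1}$ is a positive supersolution of the same equation. So the inequality holds in all of $\Omega$ by the maximum principle.

The sequence $a_k$ is locally stationary, with the smooth limit $\sum\theta_ka^{(k)}$. The $u_k$ converge locally uniformly to a solution of the limit equation which lies between $u/2$ and $2u$. This proves Proposition~\ref{realise}. \qed

\section{Building a flow from a Green function}\label{s:green}

\begin{prop}\label{converse}
Let $L$ be an elliptic operator such that $u=G_L(X_0,\cdot)\approx\delta^\alpha$ near $E$. Then $\Omega$ is a John domain, it carries a conservative $d$-flow, and $\omega_L^{X_0}(B(x,r))\approx r^d$ for $x\in E$ and $0<r\le\diam E$.
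\end{prop}

\begin{proof}
Let $X$ be close to $E$, and put $B_X=\overline B(X,(1-\kappa)\delta(X))$. On the segment from $X$ to a nearest point of $E$, take the point $Y$ with $\delta(Y)=2\kappa\delta(X)$. If $\kappa$ is small, $u(Y)\le u(X)/2$. Harnack's inequality for $\max_{B_X}u-u$ gives the first of the following estimates, and the inequalities of Moser and Poincar\'e give the second:
\begin{equation}\label{growth}
\max_{B_X}u\ge(1+c)u(X),\qquad\int_{B_X}|\nabla u|^2\ge c\,\delta(X)^{n-2+2\alpha}.
\end{equation}
Iterating the first estimate a bounded number of times leads from $X$ to a point where $\delta\ge10\delta(X)$. So all cubes of large generation have parents. The other cubes are finitely many, and $\Omega$ is a John domain by Lemma~\ref{parent}.

We next distribute the flux of $u$ over each generation. Fix $N$ such that $2^{-(j+N)\alpha}<u<2^{-(j-N)\alpha}$ on $B_X$ whenever $X\in V\in\W_j$ and $j$ is large. Let $F_j$ be the continuous function of $u$ that equals $0$ below this range, equals $1$ above it, and is affine in between. Consider the positive measure
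$$d\nu_j=A^T\nabla u\cdot\nabla F_j\,dX.$$
For large $j$, the measures $\nu_j$, $\nu_{j+1}$ and the function $F_j-F_{j+1}$ are supported in the union $\Sigma_j$ of the cubes whose generation is within $2N+1$ of $j$. All these cubes are at a bounded $\rho$-distance from $\W_j$. So there are functions $\xi_V\ge0$, $V\in\W_j$, with sum $1$ on $\Sigma_j$, such that $|\nabla\xi_V|\lesssim2^j$, $\xi_V$ is supported within a bounded $\rho$-distance of $V$, and $\xi_V\ge c$ on $B_X$ for $X\in V$. Put
$$m_j(V)=\int\xi_V\,d\nu_j,\qquad m_j'(V)=\int\xi_V\,d\nu_{j+1}.$$
By \eqref{growth} and Caccioppoli's inequality, $m_j(V)\approx2^{-jd}$. The numbers $\int\xi_V\xi_{V'}\,d\nu_{j+1}$ define a transport of $m_j'$ to $m_{j+1}$ by steps of bounded length.

We claim that $m_j$ can be transported to $m_j'$ over a bounded distance too. The argument is of a type familiar from \cite{La}. Call two cubes of $\W_j$ adjacent if the supports of their functions $\xi$ meet. For $Z\subset\W_j$, let $Z_r$ be the $r$-neighbourhood of $Z$ in this graph. Testing the equation with $(F_j-F_{j+1})\sum_{V\in Z}\xi_V$ gives
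$$|m_j(Z)-m_j'(Z)|\le C2^{-jd}\,\#(Z_1\setminus Z)\le C_1m_j(Z_1\setminus Z).$$
In particular the total masses agree. Put $\beta_r=m_j(Z_r\setminus Z)$ and apply the last estimate to $Z_r$:
$$m_j'(Z_r)\ge m_j(Z)+\beta_r-C_1(\beta_{r+1}-\beta_r).$$
If $m_j'(Z_R)<m_j(Z)$, it follows that $\beta_{r+1}>(1+1/C_1)\beta_r$ for $1\le r\le R$. On the other hand, counting cubes gives $\beta_r\le Cr^n\beta_1$. This is a contradiction when $R$ is a large constant. So $m_j(Z)\le m_j'(Z_R)$ for all $Z$, and the claim follows from the weighted form of Hall's marriage theorem.

Composing the two transports defines $\phi$ in all large generations. In the finitely many others we use any positive couplings with the same total mass. This is a conservative $d$-flow.

Finally, if $\psi$ is smooth and vanishes near $X_0$, then $\int\psi\,d\nu_j=-\int F_jA^T\nabla u\cdot\nabla\psi$. By \eqref{riesz} the $\nu_j$ converge weakly to $\omega_L^{X_0}$, and so do the $m_j$, viewed as measures on the centres of the cubes. Hence $\omega_L^{X_0}$ is obtained from $m_j$ by moving mass over Euclidean distances at most $C2^{-j}$. In a John domain, a ball $B(x,C2^{-j})$ with $x\in E$ contains at least one cube of $\W_j$ and meets a bounded number of them. This gives $\omega_L^{X_0}(B(x,r))\approx r^d$.
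\end{proof}

\section{Counting the sides of a John domain}\label{s:sides}

In this section $\Omega$ is a John domain, $E$ is $(n-1)$-regular, and $\sigma=\Hd^{n-1}|_E$. Fix parents as in Lemma~\ref{parent}. The \emph{ancestors} of $V$ are $V,pV,p^2V,\dots$. Choose $C_0$ with $\diam(V\cup pV)\le C_0\ell(V)$. Then an ancestor $\widehat V$ of $V$ satisfies
\begin{equation}\label{anc}
\dist(x,\widehat V)\le\dist(x,V)+C_0\ell(\widehat V)\qquad\text{for all }x.
\end{equation}
Put $\Lambda=4C_0+100n$. For $x\in E$ define the cones
$$\Gamma_i(x)=\{V\in\W_i:\dist(x,V)\le\Lambda2^{-i}\},\qquad\Gamma^*_i(x)=\{V\in\W_i:\dist(x,V)\le7\Lambda2^{-i}\}.$$
These sets have bounded cardinality. By \eqref{anc} they are not empty, each of the two cones is stable under taking ancestors, and
\begin{equation}\label{narrow}
p^4\big(\Gamma^*_{i+4}(x)\big)\subset\Gamma_i(x).
\end{equation}
Given $R$, write $V\succeq V'$ if there is an $R$-descent from $V$ to $V'$. This is a partial order on $\W$.

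\begin{prop}\label{sides}
There are constants $R\ge R_0$, $M$ and $c>0$ with the following property. For all $j\le J$ and $W\in\W_j$ there is a Borel set $F_W\subset E$ with $\sigma(F_W)\ge c\,\ell(W)^{n-1}$ such that, for every $x\in F_W$:
\begin{enumerate}
\item[a)] $W\in\Gamma_j^*(x)$, and $W\succeq U$ for some $U\in\Gamma^*_J(x)$;
\item[b)] for all but at most $M+3$ values of $i\in(j,J)$, whenever $V\in\Gamma^*_i(x)$ and $V'\in\Gamma^*_{i'}(x)$ with $i'>i$, two of the cubes $W,V,V'$ are comparable.
\end{enumerate}
\end{prop}

The idea is as follows. If another side of $\Omega$ is present near $W$, the isoperimetric inequality provides a wall of definite area between that side and the side of $W$. Such a wall is flat at most scales, and a flat wall leaves no room for a third side. So either the two sides persist, or they meet, and then everything below the meeting point can be reached from $W$.

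That a separating set is flat at most scales is a principle going back to \cite{DJ}. We need a version for walls with holes. We prove it by telescoping the defect in a triangle inequality, as in quantitative differentiation \cite{CKN}.

Let $P_t$ be the heat semigroup. For $\eta=2^{-m}$, $r>0$ and a bounded function $f$, put
$$\mathcal D_rf=P_{(1-\eta^2)r^2}|\nabla P_{\eta^2r^2}f|-|\nabla P_{r^2}f|\ge0 .$$
If $f$ is the indicator of a bounded set of perimeter $\mathcal P$, then $\|\nabla P_{r^2}f\|_1$ is nonincreasing in $r$ and at most $\mathcal P$. Therefore
\begin{equation}\label{telescope}
\sum_i\int_{\R^n}\mathcal D_{2^{-i}}f\le m\mathcal P.
\end{equation}

\begin{lm}\label{flat}
There is $\eta=2^{-m}$, depending only on $n$ and $\Lambda$, with the following property. Let $0\le f\le1$, let $r$ be a power of $2$, and let $y\in Z\subset B(y,20\Lambda r)$. Suppose that $\int_{B(y,r)}\mathcal D_rf\le\eta r^{n-1}$. Suppose also that, for every $z\in Z$ and every power of two $t\in[\eta r,r]$, there are two cubes of side $t$ within distance $2\Lambda t$ of $z$, with $f=0$ a.e.\ on one and $f=1$ a.e.\ on the other. Then $Z$ lies within distance $r$ of a hyperplane through $y$.
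\end{lm}

\begin{proof}
Take $y=0$ and $r=1$, and suppose that $(f_m,Z_m)$ are counterexamples for $m\to\infty$. We may assume that $f_m\to f$ weak-$*$ in $L^\infty$. Fix $t\in(0,1)$. Then $\nabla P_tf_m\to\nabla P_tf$ pointwise and boundedly. As soon as $\eta^2\le t$,
$$0\le P_{1-t}|\nabla P_tf_m|-|\nabla P_1f_m|\le\mathcal D_1f_m .$$
Hence $P_{1-t}|\nabla P_tf|=|P_{1-t}\nabla P_tf|$ in the unit ball. The heat kernel is positive, so $\nabla P_tf$ is everywhere a nonnegative multiple of one unit vector. Letting $t\to0$, we find that $f(X)=q(X\cdot v)$ for a unit vector $v$ and a nondecreasing function $q$ with values in $[0,1]$.

Let $z$ be a limit point of a sequence $z_m\in Z_m$. There are cubes arbitrarily close to $z$ on which $f=0$, and others on which $f=1$. So $q$ jumps from $0$ to $1$ at $z\cdot v$. The origin is such a point, so $z\cdot v=0$. But we can choose $z_m$ with $|z_m\cdot v|>1$, a contradiction.
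\end{proof}

Say that the generation $i$ is \emph{simple at} $y\in E$ if, among any three cubes of $\Gamma_i^*(y)$, two are at $\rho$-distance at most $R_1$. We fix $R_1\ge R_0+1$ so large that, with $r=2^{-i}$,
\begin{equation}\label{simple}
\text{$i$ is simple at $y$ if $E\cap B(y,20\Lambda r)$ lies within distance $r$ of a hyperplane.}
\end{equation}
This is possible. Two of the three centres lie in the same closed half-space. Move both by $3r$ perpendicularly away from the hyperplane, and join the new points by a segment. The resulting path has length at most $20\Lambda r$ and stays at distance at least $2r$ from $E$.

\begin{proof}[Proof of Proposition \ref{sides}]
We rescale and renumber the generations so that $j=0$ and $\ell(W)=1$. Some generations may now be negative. Put $B_0=B(x_W,2\Lambda)$ and $E_1=E\cap3B_0$. Then $W\in\Gamma_0^*(x)$ for all $x\in E_1$.

\medskip
{\bfseries Step 1. Colours.} Let $k\ge R_0+1$ be a large number, to be chosen in Step 5. No constant in Steps 1--4 depends on $k$. Let $\mathcal T$ be the set of cubes of generation $\le0$ that meet $4B_0$. It has a bounded cardinality $N_0$, and it contains $\Gamma_0(x)$ for all $x\in E_1$.

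A cube of $\mathcal T$ is \emph{red} if it can be joined to $W$ by a sequence in $\mathcal T$ whose consecutive terms are at $\rho$-distance at most $k$. A cube of positive generation is red if its ancestor in $\W_0$ is red. All other cubes are \emph{blue}. Thus
\begin{equation}\label{gap}
\rho(W,V)\le N_0k\quad\text{and}\quad\rho(V,V')>k\qquad\text{if $V\in\mathcal T$ is red and $V'\in\mathcal T$ is blue.}
\end{equation}

For $x\in E_1$ let $s(x)$ be the smallest $i\ge0$ for which one of the following happens: $i=J$; all cubes of $\Gamma_i(x)$ have the same colour; $\Gamma_i(x)$ contains a red and a blue cube at distance at most $R_1$. Define
$$F=\{x\in E_1:\Gamma_{s(x)}(x)\text{ contains a red cube}\},\qquad D(y)=\inf_{x\in E_1}\big(|y-x|+2^{-s(x)}\big).$$
The function $D$ is $1$-Lipschitz, and $D\ge2^{-J}$.

Call a cube $V$ \emph{active} if $D(x_V)\le2\Lambda\ell(V)$. There are finitely many active red cubes. Let $f$ be the indicator of their union. If $x\in E_1$ and $0\le i<s(x)$, all cubes of $\Gamma_i(x)$ are active and both colours occur among them. So
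\begin{equation}\label{mixed}
\Gamma_i(x)\text{ contains a cube where $f=1$ and a cube where $f=0$ a.e.,}\quad0\le i<s(x).
\end{equation}

{\bfseries Step 2. The perimeter is bounded.} Call $V$ a \emph{border cube} if it is active and red, has generation $i\ge1$, and has a neighbour $V'$ that is inactive or blue. Put $\Delta_V=E\cap B(x_V,\ell(V))$. We claim that
\begin{equation}\label{border}
\ell(V)\le D\le3\Lambda\ell(V)\quad\text{on }\Delta_V .
\end{equation}
The upper bound holds because $V$ is active. If $V'$ is inactive, then $D(x_{V'})>\Lambda\ell(V)$ and $|x_V-x_{V'}|\le33\sqrt n\,\ell(V)$, which gives the lower bound.

Suppose that $V'$ is blue. If $V$ and $V'$ have different sizes, replace the smaller one by its parent. We get a red and a blue cube of the same generation $i_0\in\{i-1,i\}$, at distance at most $R_0+1$. Both belong to $\Gamma_{i_0}(x)$ for every $x\in E\cap B(x_V,2\ell(V))$. Thus $s\le i$ on $E_1\cap B(x_V,2\ell(V))$, and the lower bound follows again.

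By \eqref{border} the sets $\Delta_V$ have bounded overlap. They lie in a fixed ball, so $\sum\ell(V)^{n-1}\le C$, the sum being over border cubes. The red cubes of generation $\le0$ are bounded in number and size. Hence the set $\{f=1\}$ has perimeter at most $C$.

\medskip
{\bfseries Step 3. The set $F$ is large.} We show that $\sigma(F)\ge c$. Suppose first that all cubes of $\Gamma_0(x_W)$ are red. By \eqref{anc}, all cubes of $\Gamma_i(y)$ are then red for $i\ge1$ and $y\in E\cap B(x_W,1)$. So these points $y$ belong to $F$.

Otherwise $B_0$ contains a blue cube of side $1$, as well as the active red cube $W$. By the relative isoperimetric inequality, the perimeter of $\{f=1\}$ in $B_0$ is at least $c$.

The red cubes of generation $\le0$ do not contribute to this perimeter. Indeed, let $V'$ be a neighbour of such a cube, and suppose that $V'$ meets $B_0$. Then $V'$ is red by \eqref{gap}, applied to $V'$ or to its parent. It is active because $x_{V'}\in E_1$, so that $D(x_{V'})\le1$. Therefore the border cubes that meet $B_0$ satisfy $\sum\ell(V)^{n-1}\ge c$.

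Let $V\in\W_i$ be one of them, and let $y\in\Delta_V$. Then $y\in E_1$, and $s(y)\le i$ by \eqref{border}. Since $V\in\Gamma_i(y)$ is red, so is its ancestor in $\Gamma_{s(y)}(y)$. Thus $\Delta_V\subset F$, and bounded overlap gives $\sigma(F)\ge c$.

\medskip
{\bfseries Step 4. Most generations are simple.} We claim that
\begin{equation}\label{packing}
\int_{E_1}\#\{0\le i\le s(y):i\text{ is not simple at }y\}\,d\sigma(y)\le C .
\end{equation}
Let $0\le i\le s(y)$ and $r=2^{-i}$, so that $D(y)\le r$. If $i$ is not simple at $y$, then one of the following holds:
\begin{enumerate}
\item[(i)] $D(z)\ge\eta r$ for some $z\in E\cap B(y,20\Lambda r)$;
\item[(ii)] $\int_{B(y,r)}\mathcal D_rf>\eta r^{n-1}$.
\end{enumerate}
Indeed, if (i) fails, every such $z$ is within $\eta r$ of a point $x\in E_1$ with $2^{-s(x)}<\eta r$. Then \eqref{mixed} provides the cubes required in Lemma~\ref{flat}. If (ii) fails too, that lemma and \eqref{simple} show that $i$ is simple.

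By Fubini's theorem and the regularity of $E$, the set of $y$ for which (ii) holds has measure at most $C\int\mathcal D_rf$. The sum over $i$ is bounded, by \eqref{telescope} and Step 2.

For (i), let $Y_i$ be the set of points of $E\cap20B_0$ where $\eta r/2\le D\le22\Lambda r$. If (i) holds, $Y_i$ contains $E\cap B(z,\eta r/2)$, so $\sigma(Y_i\cap B(y,21\Lambda r))\gtrsim r^{n-1}$. By Fubini's theorem again, the set of such $y$ has measure at most $C\sigma(Y_i)$. The sets $Y_i$ have bounded overlap, and \eqref{packing} follows.

Let $F_W$ be the set of $x\in F$ for which at most $M$ generations in $[0,s(x)]$ are not simple. By Step 3 and \eqref{packing}, we can fix $M$, independently of $k$, so that $\sigma(F_W)\ge c$.

\medskip
{\bfseries Step 5. Descents.} Now choose $k=2R_0(M+1)+R_1$ and $R=(N_0+3)k$. Call a cube of generation $\ge0$ \emph{nearly red} if it is within distance $2k$ of a red cube of the same generation. By \eqref{gap}, we can descend from $W$ along the ancestors of that red cube, and change to the nearly red one at the last step. Thus
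\begin{equation}\label{reach}
W\succeq U\quad\text{whenever $U$ has positive generation and a nearly red ancestor.}
\end{equation}

Let $x\in F_W$ and $s=s(x)$. We claim that
\begin{equation}\label{all}
\text{if $s<J$, all cubes of $\Gamma_s(x)$ are nearly red.}
\end{equation}
If these cubes have the same colour, they are red because $x\in F$. Otherwise $\Gamma_s(x)$ contains a red cube $V_1$ and a blue cube $V_2$ with $\rho(V_1,V_2)\le R_1$. Applying \eqref{gap} to their ancestors in $\W_0$ gives $k<2R_0s+R_1$, that is, $s>M+1$. So some generation $i\in[s-M-1,s-1]$ is simple at $x$. Since $i<s$, the ancestors of $V_1$ and $V_2$ in $\W_i$ are more than $R_1$ apart. The ancestor in $\W_i$ of any $U\in\Gamma_s(x)$ is therefore within $R_1$ of one of them. Hence $\rho(U,V_1)\le2R_0(M+1)+2R_1\le2k$, which proves \eqref{all}.

Property a) is trivial if $J=0$. Otherwise it follows from \eqref{reach}, using \eqref{all} if $s<J$ and the definition of $F$ if $s=J$.

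For b), we exclude the values $s+1,s+2,s+3$ and the non-simple values $i\le s$. If $i\ge s+4$, then $V$ has an ancestor in $\Gamma_s(x)$ by \eqref{narrow}, and $W\succeq V$ by \eqref{all} and \eqref{reach}. If $i\le s$ is simple, consider three cubes of $\Gamma_i^*(x)$: a red one, which exists because $x\in F$; the cube $V$; and the ancestor $\widehat V'$ of $V'$. Two of them are within distance $R_1$. If the red cube is one of the two, then $W\succeq V$ or $W\succeq V'$ by \eqref{reach}. If not, $\rho(V,\widehat V')\le R_1$, and we descend from $V$ to $V'$ along the ancestors of $V'$.
\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{general} and \ref{almost}}\label{s:proof}

\begin{lm}\label{poles}
If the transposed operator $L^T$ has a supersolution $u\approx\delta^\alpha$ on $\Omega$, then $\omega_L^X(B(x,r))\le C(r/\delta(X))^d$ for all $X\in\Omega$, $x\in E$ and $r>0$.
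\end{lm}

\begin{proof}
We may assume that $r<\delta(X)/10$. On $\partial B(X,\delta(X)/2)$ we have
$$G_L(X,\cdot)\lesssim\delta(X)^{2-n}\approx\delta(X)^{-d}u.$$
By the maximum principle, $G_L(X,\cdot)\lesssim\delta(X)^{-d}u$ outside this ball. Then \eqref{riesz} and Caccioppoli's inequality give $\omega_L^X(B(x,r))\lesssim r^{n-2}\sup_{B(x,4r)}G_L(X,\cdot)\lesssim(r/\delta(X))^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Given a conservative flow, take $L$, $u$ and $g$ from Proposition~\ref{realise}. Testing the equation with $(u-t)_+$ and letting $t\to0$ shows that $u\in H_0^1(\Omega)$. So $u$ is the Green potential of the bounded, compactly supported function $g$. Since $G_L$ is symmetric, Harnack's inequality gives $G_L(X_0,\cdot)\approx u\approx\delta^\alpha$ near $E$. Thus 1 implies 3. Clearly 3 implies 2, and 2 implies 1 by Proposition~\ref{converse}.

The same proposition gives the John condition and $\omega_L^{X_0}(B(x,r))\approx r^d$. Hence $E$ is $d$-regular and $\omega_L^{X_0}\approx\Hd^d|_E$. The bound for the other poles is Lemma~\ref{poles}, applied to $\min(G_L(X_0,\cdot),1)$.
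\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem~\ref{general}, we only have to find a conservative $(n-1)$-flow in a John domain with $(n-1)$-regular boundary. Fix $J$ and take the sets $F_W$ of Proposition~\ref{sides}. For $x\in E$, let $\mathcal F(x)$ be the set of cubes $W$ of generation $\le J$ with $x\in F_W$. These cubes lie in the cone $\Gamma^*(x)$.

Consider an antichain in $\mathcal F(x)$, with a largest cube $W$ and a smallest cube $V'$. By b), its elements belong to at most $M+5$ generations. So its cardinality is at most a constant $N_1$. By Dilworth's theorem \cite{Di}, a finite partially ordered set whose antichains have at most $N_1$ elements is the union of $N_1$ chains. We apply this to $\mathcal F(x)$.

Each nonempty chain is contained in an $R$-descent from $\W_0$ to $\Gamma^*_J(x)$: extend it upwards by parents, and downwards by a). We choose these descents so that they depend on $x$ only through the finite sets $\mathcal F(x)$ and $\Gamma^*_J(x)$. Put
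$$\phi_J(e)=\int_E\#\{\text{descents chosen for $x$ that use the step }e\}\,d\sigma(x).$$
The source of $\phi_J$ vanishes in the generations $1,\dots,J-1$. If $V$ has generation $<J$, then $\phi_J^+(V)\ge\sigma(F_V)\ge c\,\ell(V)^{n-1}$. A descent chosen for $x$ can pass through $V$ only if $\dist(x,V)\le C\ell(V)$, so $\phi_J^+(V)\le C\ell(V)^{n-1}$. A pointwise limit of a subsequence of the $\phi_J$ is the required flow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
Fix $t\in(s,d)$. We use a theorem of Azzam \cite{Az1}, which extends \cite{KNN}. It says that if \eqref{content} holds with $t<d\le n-1$, then every $X\in\Omega$ is the centre of a chord-arc, hence John, subdomain $\Omega_X$ with $\Hd^t_\infty(\partial\Omega_X\cap E)\gtrsim\delta(X)^t$, all constants being independent of $X$.

Apply this to the centre of a cube $W\in\W$. Frostman's lemma gives a probability measure $\pi_W$ on $\partial\Omega_X\cap E$ with $\pi_W(B(y,r))\lesssim(r/\ell(W))^t$. Every point $x$ of this set is the limit of an $R$-descent from $W$, with $R$ uniform. Indeed, we can follow a John curve from $X$ to $x$ and record the first cube met in each later generation. For measurability, we choose for $x$ the lexicographically first $R$-descent from $W$ that converges to $x$. Put
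$$\phi(e)=\sum_W\ell(W)^s\,\pi_W\{x:\text{the descent from $W$ to $x$ uses }e\}.$$
Then $\mu(V)=\ell(V)^s$. In each generation only a bounded number of cubes $W$ have a descent through $V$, and such descents end within $C\ell(V)$ of $V$. So
$$\ell(V)^s\le\phi^+(V)\le C\sum_{m\ge0}(2^m\ell(V))^s2^{-mt}\le C\ell(V)^s .$$
Thus $\phi$ is an $s$-flow. Proposition~\ref{realise} and Lemma~\ref{poles}, with $s$ in place of $d$, finish the proof.
\end{proof}

\section{A Cantor set with no good operator}\label{s:cantor}

We now prove Theorem~\ref{negative}. As in \cite{BJ}, one part of the boundary will screen another. The screens have finer and finer meshes, so that they eventually defeat every ellipticity constant.

\medskip
{\bfseries The set.} Take a compact set $T\subset[1/4,1/2]$ which contains both endpoints and is regular of dimension $d-n+1\in[0,1)$; it is finite if $d=n-1$. Then $Z=\{X\in\R^n:|X|\in T\}$ is $d$-regular. By building $T$ from many small disjoint copies of one set, we can make $\Hd^d(Z)$ as large as we like. We can therefore arrange that, for all small $s$, a maximal $s$-separated subset of $Z$ has between $(10/s)^d$ and $Cs^{-d}$ points.

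Put $s_k=2^{-k-k_0}$ with $k_0$ large. Let $Z_k$ be such a subset for $s=s_k$, and put $\eps_k=(\#Z_k)^{-1/d}$, so that $cs_k\le\eps_k\le s_k/10$. Generation $0$ consists of the closed unit ball. The children of a ball $\overline B(z,r)$ of generation $k$ are the balls $\overline B(z+ry,\eps_kr)$, $y\in Z_k$. The balls of generation $k$ have a common radius $r_k$ and are at least $8r_k$ apart. Let $E$ be the limit set.

The natural probability measure on $E$ gives mass $r_k^d$ to each ball of generation $k$. If $x\in E$ and $r_{k+1}\le r\le r_k$, then $B(x,r)$ meets one ball of generation $k$, and about $(r/r_{k+1})^d$ of its children. So $E$ is $d$-regular, and this measure is comparable to $\Hd^d|_E$. For $x\in E$, the annuli $\{2r_k<|X-x|<8r_k\}$ do not meet $E$. Hence no subset of $E$ has a positive density at any point, and $E$ is purely unrectifiable when $d=n-1$.

\medskip
{\bfseries The elliptic measure.} Let $L$ be any elliptic operator on $\Omega=B(0,2)\setminus E$, and write $\omega=\omega_L$. Since $d>n-2$, the set $E$ satisfies the capacity density condition, and solutions are H\"older continuous at the boundary \cite[Chapter 6]{HKM}. In particular, there are $C$ and $\beta>0$, depending on $L$, such that
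\begin{equation}\label{holder}
\omega^Y(\partial\Omega\setminus B(x,r))\le C(|Y-x|/r)^\beta\qquad\text{for }x\in E,\ r<1,\ Y\in\Omega.
\end{equation}

Fix $X\in\Omega$ and $\gamma\in(0,1)$. Let $k$ be large, so that in particular $X$ lies outside the balls of generation $k$. For such a ball $B=\overline B(z,r)$, let $\Sigma=\partial B(z,r/2)$. Call a child of $B$ \emph{inner} if its centre is at distance at least $s_k^\gamma r$ from $\Sigma$, and let $I(B)$ be the part of $E$ in the inner children. This set lies inside $\Sigma$.

Every $Y\in\Sigma$ is within $2s_kr$ of a point $x\in E$. The ball $B(x,s_k^\gamma r/2)$ does not meet $I(B)$, and $B(x,r/4)\subset B$. So \eqref{holder} gives
$$\omega^Y(I(B))\le Cs_k^{(1-\gamma)\beta}\quad\text{and}\quad\omega^Y(E\cap B)\ge1/2\qquad\text{for }Y\in\Sigma\cap\Omega .$$
The maximum principle in the part of $\Omega$ outside $\Sigma$ yields
$$\omega^X(I(B))\le Cs_k^{(1-\gamma)\beta}\,\omega^X(E\cap B).$$
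Let $I_k$ be the union of the sets $I(B)$ over generation $k$. Summing over $B$ and $k$, we get $\sum_k\omega^X(I_k)<\infty$. By the Borel--Cantelli lemma, $\omega^X|_E$ is carried by
$$S_\gamma=\bigcup_m\bigcap_{k\ge m}(E\setminus I_k).$$

For large $k$ a fixed proportion of the children of each ball are inner, because $1/4\in T$. Hence $\Hd^d(S_\gamma)=0$, and $\omega^X|_E$ is singular. Moreover, at most $Cs_k^{-d+\gamma(d-n+1)}$ children of a ball are not inner. Since $\eps_k\approx s_k\to0$, it follows that $\dim S_\gamma\le d-\gamma(d-n+1)$. Intersecting the sets $S_\gamma$ along a sequence $\gamma\to1$ gives a carrier of dimension at most $n-1$. \qed

\section{Variants and open questions}\label{s:open}

Flows are easy to find when $\Omega$ has only one side, that is, when it satisfies the corkscrew and Harnack chain conditions. If $\partial\Omega$ is $d$-regular, one can then take
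$$\phi(V,V')=\int_{\partial\Omega}\frac{\mathbf 1_{\Gamma_j(x)}(V)\,\mathbf 1_{\Gamma_{j+1}(x)}(V')}{\#\Gamma_j(x)\,\#\Gamma_{j+1}(x)}\,d\Hd^d(x),\qquad V\in\W_j,\ V'\in\W_{j+1}.$$
So Theorem~\ref{general} applies to Ahlfors regular snowflake surfaces, which are among the higher dimensional examples asked for in \cite{P}.

For $n-1<d<n$, the John condition is not enough. Start from a ball with a flat disc removed. From the middle of each Whitney cube of this domain remove a small copy of a fixed self-similar $d$-regular Cantor set, except in a small half-ball resting on the centre of the disc. The result is a John domain with $d$-regular boundary. Every elliptic measure charges the base of the half-ball, which is a null set for $\Hd^d$.

The geometric part of our argument also says something about the Laplacian. Run a conservative $(n-1)$-flow as a Markov chain starting from a cube $W$. The law of its endpoint is at most $C\ell(W)^{1-n}\sigma$, so John curves join $W$ to a large piece of the nearby boundary. This is the weak local John condition. By \cite{AHMMT}, the harmonic measure of a John domain with $(n-1)$-regular boundary is therefore weak-$A_\infty$ if and only if the boundary is uniformly rectifiable. See \cite{Ca} for recent work on conditions that imply the weak local John condition.

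Two questions remain open. The first is whether Theorem~\ref{main} holds in the plane. Section~\ref{s:sides} works there without change, so the flow exists. But the wires of Section~\ref{s:coef} would have to cross at different potentials, and a planar proof needs a way to uncross them.

The second is to describe the regular sets that admit an operator with $\omega_L\ll\Hd^d$, when nothing is required of the Green function. Theorem~\ref{negative} shows that some connectivity is needed. Theorem~\ref{main} shows that, in codimension one and for $n\ge3$, the John condition is sufficient.

\end{document}
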